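\documentclass{amsart}
\usepackage{amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\IN}{\mathbb N}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Orb}{\mathcal O}
\newcommand{\FD}{\mathsf F}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\eucl}{\mathrm{eucl}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ran}{\operatorname{Ran}}

\title[Dirac Operators in Negative Curvature]{Absolutely Continuous Spectrum at Every Disorder for Dirac Operators in Negative Curvature}
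\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the universal cover of a closed negatively curved manifold whose dimension is not divisible by four. Let $g$ be a stationary random metric on $M$ which is quasi-isometric to the lifted metric and has scalar curvature bounded from below. We prove that, almost surely, the Dirac operator $D_g$ has absolutely continuous spectrum of infinite multiplicity at almost every real energy. This remains true after adding a stationary random potential of any strength. No decay, smallness or independence is assumed, and the statement fails in every dimension divisible by four. As a consequence, the absolutely continuous part of $D_g$ is stable under the Ricci flow, without any integrability of the Ricci tensor.
\end{abstract}

\subjclass[2020]{Primary 58J50, Secondary 47B80, 53C27, 53E20, 58J20}

\maketitle

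\tableofcontents

\section{Introduction}

Let $(M,h)$ be the universal cover of a closed oriented Riemannian manifold of dimension $n\geq 2$ with sectional curvatures $\leq -1$, and let $\Gamma$ be the deck group. The basic example is the hyperbolic space $\mathbb H^n$. The manifold $M$ has a unique spin structure, so every complete metric $g$ on $M$ determines a self-adjoint Dirac operator $D_g$. We are concerned with the following problem.\vspace{1mm}

\emph{Does the absolutely continuous spectrum of the Dirac operator survive perturbations of the metric which are neither small nor decaying at infinity?}\vspace{1mm}

For decaying perturbations one has scattering theory. Boldt and G\"uneysu \cite{BG} proved that the wave operators for $D_g$ and $D_h$ exist and are complete if the metrics are quasi-isometric with bounded curvatures, and their deviation up to first order is bounded and integrable against explicit weights. They deduced that such perturbations of $\mathbb H^n$ retain $\spec_{\mathrm{ac}}=\R$, and that a Ricci flow preserves the absolutely continuous spectrum if its Ricci tensor is suitably integrable.

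We treat the opposite regime, in which the perturbation is statistically the same everywhere. A random pair $(g,V)$, consisting of a smooth metric and a smooth real function on $M$, is called \emph{stationary} if $(\gamma^*g,\gamma^*V)$ has the same law as $(g,V)$ for all $\gamma\in\Gamma$. We write $g\sim h$ if $\Lambda^{-2}h\leq g\leq\Lambda^2h$ for some $\Lambda\geq1$. We say that a self-adjoint operator has \emph{maximal absolutely continuous spectrum} if its absolutely continuous part is unitarily equivalent to multiplication by the variable in $L^2(\R;\ell^2)$. In other words, the absolutely continuous multiplicity is infinite at almost every $\lambda\in\R$. Our main result is the following (cf.\ Theorem \ref{main}).\vspace{3mm}

Let $n\not\equiv0\pmod 4$ and let $(g,V)$ be stationary with $g\sim h$ almost surely. Assume that for all compact $K\subset M$ one has
\begin{equation}\label{moment}
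\IE\sup_K\big(V^2+\scal_g^-\big)^{n/2}<\infty,
\end{equation}
where $\scal^-_g$ is the negative part of the scalar curvature.\vspace{1mm}

a) Almost surely, $D_g+V$ has maximal absolutely continuous spectrum. In particular, $\spec_{\mathrm{ac}}(D_g+V)=\R$.\vspace{1mm}

b) The mean displacement under $e^{-it(D_g+V)}$ grows linearly in $t$, in the time averaged sense \eqref{ballistic}.\vspace{3mm}

The curvature of $g$ may have either sign, $V$ may be arbitrarily large, and no mixing or regularity of the law is required. On $\mathbb H^n$, part a) says that the absolutely continuous part of $D_g+V$ is unitarily equivalent to the unperturbed Dirac operator, which is the spectral conclusion one would draw from complete wave operators. The condition on $n$ cannot be removed: by \cite{CP}, the Dirac operator of the complex hyperbolic space of real dimension $4k$ has gaps in its continuous spectrum. In odd dimensions we obtain the analogous result for the Hodge Laplacian (Corollary \ref{hodge}). We do not exclude additional singular spectrum, and we do not settle the case of $\mathbb H^{4k}$.\vspace{2mm}

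Earlier work falls into three groups. The scattering criteria \cite{MS,HPW,GT,BG} all need decay, which a nontrivial stationary perturbation never has (Remark \ref{nodecay}). For stationary random Schr\"odinger operators, absolutely continuous spectrum is known at weak disorder on trees \cite{Kl,ASW}. It has recently been obtained on the hyperbolic square lattice by Becker and Oltman \cite{BO}, and announced for $\mathbb Z^d$, $d\geq3$, in \cite{OA}. These results restrict the size of the disorder and use independence or weak correlations. Finally, there are topological arguments. Roe's coarse index \cite{Roe} excludes spectral gaps for odd dimensional Dirac operators, but does not detect the spectral type. Nomura, Koshino and Ryu \cite{NKR} predicted that a massless Dirac particle in flat space of dimension two or three is not localized by any random scalar potential. For related surface models, Prodan and Schulz-Baldes \cite{PS} proved that the fractional moment bounds of localization theory must fail. Absolutely continuous spectrum has been derived from an index for one-dimensional edges \cite{ABJ,BW,BC,BY}, where the basic mechanism is a trace class commutator with a half-space projection. Such a commutator is not available on $M$, which has only one end. We know of no earlier result giving absolutely continuous spectrum for Dirac operators of stationary random metrics on $\mathbb H^n$, even at weak disorder.\vspace{2mm}

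The proof has three steps, of which the first two are deterministic. Put $H=D_g+V$. First, we show that for every point $p$, every energy $\lambda$ and every small $\eta>0$, the operator $\eta(H-\lambda-i\eta)^{-1}$ transmits a definite amount of mass between points which subtend a definite angle at $p$ (Theorem \ref{transmission}). The reason is that a Callias-type operator has a nonzero index, which lies in $\mathbb Z$ for odd $n$ and in $\mathbb Z_2$ for $n\equiv2\pmod4$. Second, by conservation of the current, this mass either passes through a ball $B(p,R)$ or makes a detour around it (Theorem \ref{flux}). Third, stationarity allows us to average over $p$ in an orbit of $\Gamma$, and negative curvature then shows that the expected contribution of the detours is $O(e^{-R})$, uniformly in $\eta$, for almost every $\lambda$. Thus a fixed ball carries a current which persists as $\eta\downarrow0$. This forces absolutely continuous spectrum, and using many balls at once gives infinite multiplicity.

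Several ingredients are borrowed. Pulling back the Bott class by the inverse of the exponential map is a standard device, see \cite{GL,Roe}, and the index computation is a variant of those in \cite{Ca,AS}. That a nonzero index obstructs the decay of kernels is familiar from the quantum Hall effect \cite{BES,PS}. The averaging is the mass transport principle, used in a similar spirit for percolation in \cite{BS}. The new point is that, in negative curvature, the flux inequality turns these ingredients into a statement about the spectral type.\vspace{2mm}

Our hypotheses are preserved by the Ricci flow, which gives the following stability result (cf.\ Theorem \ref{ricci}).\vspace{2mm}

Let $n\not\equiv0\pmod4$ and let $g$ be a stationary random metric. Assume that almost surely $g\sim h$ and $g$ is the initial value of a Ricci flow $(g_s)_{s\in[0,S]}$ with bounded curvature. Then for every $s\in[0,S]$, almost surely, the absolutely continuous parts of $D_{g_s}$ and $D_g$ are unitarily equivalent, and so are those of their squares.\vspace{3mm}

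Section \ref{prel} fixes the notation and contains the two geometric lemmas that we need. The transmission bound is proved in section \ref{index} and the flux inequality in section \ref{estimates}. They are combined in section \ref{mainres}, and section \ref{flow} treats the Ricci flow. Two appendices supply the required facts on the mod $2$ index and on spectral multiplicity.

\section{Preliminaries}\label{prel}

\emph{Throughout, $(M,h)$ and $\Gamma$ are as in the introduction, and $n\not\equiv0\pmod4$ except in Example \ref{sharp}.}\vspace{2mm}

The distance $d$, the balls $B(p,R)$, the geodesic segments $[x,y]$ and the angles $\angle_p(x,y)\in[0,\pi]$ always refer to $h$. We put $\angle_p(x,y)=0$ if $p\in\{x,y\}$. We fix a point $o\in M$, its orbit $\Orb:=\Gamma o$, a bounded Borel fundamental domain $\FD$ for $\Gamma$, and the angle
\[
\alpha:=\frac1{24n}.
\]
The symbols $\|\cdot\|$ and $\|\cdot\|_q$ stand for the operator norm and the Schatten norms, and $s_1\geq s_2\geq\dots$ for singular values. For integral kernels, $|\cdot|$ is the fibrewise Hilbert--Schmidt norm.

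For a metric $g$ let $\Sigma_g$ be the spinor bundle and $\mu_g$ the volume measure. Fix $r\geq1$. An \emph{admissible pair} $(g,V)$ consists of a smooth complete metric $g$ and a smooth field $V$ of self-adjoint endomorphisms of $\Sigma_g\otimes\C^r$, where \emph{for even $n$ we require that $r=1$ and that $V$ is a real function}. We put
\[
H:=D_g\otimes1+V.
\]
By \cite{Ch}, $H$ is essentially self-adjoint on smooth compactly supported sections, and $e^{itH}$ propagates with $g$-speed at most one. Thus $\Dom(H)$ consists of all $\psi\in L^2$ with $H\psi\in L^2$ in the sense of distributions. It is preserved by every bounded $g$-Lipschitz function $\chi$, and $[H,\chi]$ is Clifford multiplication by the gradient of $\chi$. If $f$ is a Schwartz function, then by local elliptic regularity $f(H)$ has a smooth kernel with respect to $\mu_g$, this kernel is square integrable in each variable separately, and $1_Kf(H)$ is Hilbert--Schmidt for bounded $K$.

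Fix a strictly positive Schwartz function $\theta$ on $\R$ whose Fourier transform is supported in $[-1,1]$. For instance, convolve a Gaussian with $|f|^2$, where $0\neq\hat f\in C_c^\infty(-\frac12,\frac12)$. For $\lambda\in\R$ and $\eta>0$ we set
\begin{equation}\label{defG}
G_\pm=G_\pm(\lambda,\eta):=\sqrt\eta\,(H-\lambda\mp i\eta)^{-1}\theta(H).
\end{equation}
These operators are normal and $G_+^*=G_-$. Hence $|G_+(x,y)|=|G_-(y,x)|$, and the four operators $1_KG_\pm$, $G_\pm1_K$ have the same singular values. We will often assume that, for some $\Lambda\geq1$,
\begin{equation}\label{lower}
g\geq\Lambda^{-2}h.
\end{equation}
In that case $|\xi|_g\leq\Lambda|\xi|_h$ for covectors $\xi$, and $\theta(H)(x,y)=0$ whenever $d(x,y)>\Lambda$.

We identify the spinor bundles of different metrics by the fibrewise unitary maps of Bourguignon and Gauduchon \cite{BoG}. After multiplication by the square root of the volume density, these maps identify the $L^2$-spaces unitarily. Then $H$ becomes a first order operator on a fixed bundle, whose coefficients depend continuously on $(g,V)$ in the topology of $C^\infty_{\mathrm{loc}}$. Random pairs are understood to be Borel measurable for this topology. Convergence on a common core implies strong resolvent convergence, so $G_\pm$ is strongly continuous in $(g,V,\lambda,\eta)$. Singular values and Hilbert--Schmidt norms are lower semicontinuous under strong convergence. Together with the monotone class theorem, this gives the joint measurability of all quantities that we integrate below.\vspace{2mm}

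By Rauch's comparison theorem, $h$ dominates the Euclidean metric in normal coordinates at any $p\in M$, and for every curve $c$ from $x$ to $y$ which avoids $p$ one has
\begin{equation}\label{rauch}
\angle_p(x,y)\leq\int\frac{|\dot c(s)|_h}{\sinh d(p,c(s))}\,\dd s.
\end{equation}

\begin{lemma}\label{thin}
For every $\beta\in(0,\pi)$ there are constants $\rho_\beta,C_\beta$ such that the following holds for all $x,y\in M$.\\
a) If $\angle_p(x,y)\geq\beta$, then $d(p,[x,y])\leq\rho_\beta$.\\
b) The set $\Orb_\beta(x,y):=\{p\in\Orb:\angle_p(x,y)\geq\beta\}$ has at most $C_\beta(1+d(x,y))$ elements, and for all $R\geq1$,
\[
\sum_{p\in\Orb_\beta(x,y),\ d(p,x)\geq R}\frac1{\sinh d(p,x)}\leq C_\beta e^{-R}.
\]
\end{lemma}

\begin{proof}
a) Let $q\in[x,y]$ be closest to $p$ and assume $\rho:=d(p,q)>0$. By the triangle inequality, a point of $[x,y]$ at distance $s$ from $q$ has distance at least $\max(\rho,s/2)$ from $p$. So \eqref{rauch} gives
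\[
\beta\leq2\int_0^\infty\frac{\dd s}{\sinh\max(\rho,s/2)},
\]
and the right hand side tends to $0$ as $\rho\to\infty$.

b) Let $k\geq0$. If $p\in\Orb_\beta(x,y)$ and $k\leq d(p,x)<k+1$, then the point $q$ above satisfies $|d(x,q)-k|\leq\rho_\beta+1$. Hence the set of these $p$ has diameter at most $4\rho_\beta+2$, and it is empty if $k>d(x,y)+\rho_\beta$. As $\Orb$ is a locally finite orbit of isometries, the cardinality of this set is bounded independently of $x,y,k$. Summing over $k$ gives both claims.
\end{proof}

\begin{lemma}\label{cones}
For every $N\in\IN$ there are points $p_1,\dots,p_N\in\Orb$ and pairwise disjoint Borel sets $U_1,\dots,U_N\subset M$ such that $\angle_{p_i}(x,y)\leq\alpha$ for all $x,y\in M\setminus U_i$.
\end{lemma}

\begin{proof}
Choose $\beta>0$ and unit vectors $v_1,\dots,v_N\in T_oM$ with mutual angles $>3\beta$. Let $p_i\in\Orb$ be closest to $\exp_o(sv_i)$. By cocompactness and \eqref{rauch}, for large $s$ we have $\angle_o(p_i,p_j)>2\beta$ for $i\neq j$. Then the sets
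\[
U_i:=\{x\neq o:\angle_o(x,p_i)<\beta\}
\]
are disjoint. If $x\notin U_i$, then $[p_i,x]$ contains a point $q$ with $d(o,q)\leq\rho_\beta$, by Lemma \ref{thin} a). For large $s$, \eqref{rauch} gives
\[
\angle_{p_i}(x,o)=\angle_{p_i}(q,o)\leq\frac{\rho_\beta}{\sinh(d(o,p_i)-\rho_\beta)}\leq\frac\alpha2.
\]
The claim follows from the triangle inequality for angles.
\end{proof}

\section{An Index Theorem and a Transmission Bound}\label{index}

Let $W$ be the spinor module, of dimension $2^{\lfloor n/2\rfloor}$. We write Clifford multiplication by the standard basis vectors as $-i\sigma_1,\dots,-i\sigma_n$. The $\sigma_j$ are self-adjoint with $\sigma_j\sigma_k+\sigma_k\sigma_j=2\delta_{jk}$. We tensor $\Sigma_g\otimes\C^r$ with a second, constant copy of $W$, and write $\tau_j$ for the action of $\sigma_j$ on this copy. The operator $H\otimes1$ is again denoted by $H$. It commutes with every $\tau_j$.

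\begin{theorem}\label{callias}
Let $(g,V)$ be an admissible pair on $\R^n$ with $g\geq\Lambda^{-2}g_{\eucl}$ for some $\Lambda\geq1$, and put $\Phi(x):=\sum_jx_j\tau_j/|x|$. Then for every $\eta>0$ there are $\varepsilon\in\{\pm1\}$ and $0\neq\psi\in\Dom(H)$ with
\[
(H+i\varepsilon\eta\Phi)\psi=0.
\]
\end{theorem}

\begin{proof}
Let $\mathscr D$ be the space of sections $\psi$ in the Euclidean Sobolev space $W^{1,2}$ with $|x|\psi\in L^2$. With its natural norm it embeds compactly into $L^2$.

\emph{Step 1: the model operator.} For $a>0$ put
\[
A^0_\pm:=-i\sum_j\sigma_j\partial_j\pm ia\sum_jx_j\tau_j,
\]
so that
\begin{equation}\label{oscillator}
A^0_\mp A^0_\pm=-\sum_j\partial_j^2+a^2|x|^2\pm a\sum_j\sigma_j\tau_j.
\end{equation}
Thus the graph norm of $A^0_\pm$ is equivalent to the norm of $\mathscr D$. Expanding in Hermite functions, we see that $A^0_\pm:\mathscr D\to L^2$ is Fredholm with cokernel $\ker A^0_\mp$. The scalar oscillator has the simple lowest eigenvalue $na$, and the $\sigma_j\tau_j$ are commuting self-adjoint involutions of $W\otimes W$. So $\dim\ker A^0_\pm$ is $r$ times the dimension of their joint eigenspace for the signs $(\mp1,\dots,\mp1)$.

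If $n$ is even, then $\prod_{j\neq k}\sigma_j$ permutes the joint eigenspaces by reversing only the $k$-th sign. As $\dim W\otimes W=2^n$, every sign pattern occurs exactly once. Hence $\dim\ker A^0_+=\dim\ker A^0_-=1$.

If $n$ is odd, then $\prod_j\sigma_j\tau_j$ is a scalar, and $\sigma_j\sigma_k$, $j\neq k$, reverses only the $j$-th and the $k$-th sign. As $\dim W\otimes W=2^{n-1}$, each pattern with the prescribed product occurs once, and no other pattern occurs. Exactly one of the two constant patterns has this product. Hence one of $A^0_\pm$ has index $r$.

\emph{Step 2: compactly supported modifications.} Let $(g',V')$ be admissible, with operator $H'$, and let $y:\R^n\to\R^n$ be measurable and locally bounded. Assume that $g'=g_\eucl$, $V'=0$ and $y(x)=ax$ outside a compact set. We claim that one of the operators $H'\pm i\sum_jy_j\tau_j$ has a nonzero kernel in $\mathscr D$.

Join $(g_\eucl,0,ax)$ linearly to $(g',V',y)$. With the identifications of section \ref{prel} we get norm continuous families $A^s_\pm:\mathscr D\to L^2$, $s\in[0,1]$, where $A^s_-$ is the formal adjoint of $A^s_+$. Local ellipticity, \eqref{oscillator} and a partition of unity give
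\[
\|\psi\|_{\mathscr D}\leq C\big(\|A^s_\pm\psi\|+\|\psi\|\big).
\]
So the $A^s_\pm$ are semi-Fredholm, and their indices do not depend on $s$. For odd $n$ this proves the claim.

Let $n\equiv2\pmod4$. The irreducible Clifford module is unique, so there is an antiunitary map $J_0$ of $W$ which commutes with all $\sigma_j$. By Schur's lemma, $J_0^2=\pm1$. The product $\sigma_1\cdots\sigma_n$ anticommutes with each $\sigma_j$, and its square is $(-1)^{n/2}=-1$. Therefore $J_1:=J_0\sigma_1\cdots\sigma_n$ is antiunitary, commutes with each $-i\sigma_j$, and satisfies $J_1^2=-J_0^2$. In particular it is $\mathrm{Spin}(n)$-equivariant. So it acts on every spinor bundle, and it commutes with the Dirac operators, with real functions and with our identifications. Then $J:=J_1\otimes J_0$ is antiunitary and preserves $\mathscr D$, with
\[
J^2=-1,\qquad JA^s_+=A^s_-J.
\]
Consequently, for $\phi,\psi\in\mathscr D$,
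\[
\langle J\phi,A^s_+\psi\rangle=\langle JA^s_+\phi,\psi\rangle=\langle J\psi,J^2A_+^s\phi\rangle=-\langle J\psi,A^s_+\phi\rangle.
\]
By Step 1 the $A^s_+$ have index zero and $\dim\ker A_+^0=1$. Lemma \ref{modtwo} shows that $\dim\ker A^1_+$ is odd, which proves the claim.

\emph{Step 3: exhaustion.} For $k\geq1$ choose $\chi_k\in C_c^\infty(\R^n,[0,1])$ equal to $1$ on $\{|x|\leq k\}$, and put
\[
g_k:=\chi_kg+(1-\chi_k)g_\eucl,\qquad V_k:=\chi_kV,\qquad f_k(x):=\eta\max(1,|x|/k).
\]
Let $H_k$ be the operator of $(g_k,V_k)$. By Step 2, with $a=\eta/k$, there are $\psi_k\in\mathscr D$ of norm one in $L^2(\mu_{g_k})$ such that $(H_k+i\varepsilon f_k\Phi)\psi_k=0$. After passing to a subsequence, the sign $\varepsilon$ is independent of $k$.

The Euclidean gradient of $f_kx_j/|x|$ has length at most $f_k/|x|$, and $g_k\geq\Lambda^{-2}g_\eucl$. So $[H_k,f_k\Phi]$ is, away from $0$, an endomorphism field of norm at most $n\Lambda f_k/|x|$. If $\phi\in\mathscr D$ is supported in $\{|x|\geq r_0\}$, where $r_0:=2n\Lambda/\eta$, it follows that
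\[
\|(H_k+i\varepsilon f_k\Phi)\phi\|^2=\|H_k\phi\|^2+\|f_k\phi\|^2+\varepsilon\langle\phi,i[H_k,f_k\Phi]\phi\rangle\geq\frac{\eta^2}2\|\phi\|^2.
\]
Apply this to $\phi=\zeta\psi_k$, where $\zeta$ is $1$-Lipschitz, vanishes on $\{|x|\leq r_0\}$ and equals $1$ outside $K:=\{|x|\leq r_0+1\}$. We obtain
\[
\frac{\eta^2}2\big(1-\|1_K\psi_k\|^2\big)\leq\Lambda^2\|1_K\psi_k\|^2,
\]
so $\|1_K\psi_k\|$ is bounded away from zero. On any fixed ball, $\psi_k$ solves $(H+i\varepsilon\eta\Phi)\psi_k=0$ for large $k$. Hence the sequence is bounded in $W^{1,2}_{\mathrm{loc}}$, and a subsequence converges in $L^2_{\mathrm{loc}}$ to a solution $\psi\neq0$ on $\R^n$. By Fatou's lemma $\psi\in L^2(\mu_g)$, and the equation gives $\psi\in\Dom(H)$.
\end{proof}

We return to $M$. Put $\eta_\lambda:=\theta(\lambda)/(8n\sup|\theta'|)$. The constant in the next estimate does not depend on $g$, $V$, $p$ or $\eta$.

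\begin{theorem}[Transmission bound]\label{transmission}
Let $(g,V)$ be an admissible pair on $M$ satisfying \eqref{lower}. Then for all $p\in M$, $\lambda\in\R$ and $0<\eta\leq\eta_\lambda$,
\[
\eta\iint_{\{\angle_p(x,y)>\alpha\}}|G_+(x,y)|^2\,\dd\mu_g(x)\dd\mu_g(y)\geq\frac{\theta(\lambda)^2}{36n^2}.
\]
\end{theorem}

\begin{proof}
Identify $M$ with $\R^n$ by oriented $h$-normal coordinates at $p$, so that $g\geq\Lambda^{-2}g_\eucl$. Apply Theorem \ref{callias} to $(g,V-\lambda)$, and put
\[
\psi_\pm:=\tfrac12(1\pm\varepsilon\Phi)\psi,\qquad T_0:=\eta(H-\lambda-i\eta)^{-1}.
\]
Note that $\Phi$ is a self-adjoint involution. Since $\langle\psi,(H-\lambda)\psi\rangle$ is real, the equation for $\psi$ gives $\langle\psi,\Phi\psi\rangle=0$, that is, $\|\psi_+\|=\|\psi_-\|\neq0$. It also gives $(H-\lambda-i\eta)\psi=-2i\eta\psi_+$, that is, $T_0\psi_+=\frac i2\psi$. Therefore
\[
[\varepsilon\Phi,T_0]\psi_+=(\varepsilon\Phi-1)\tfrac i2\psi=-i\psi_-,
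\]
and $\|[\Phi,T_0]\|\geq1$. Hence one of the functions $u(x)=x_j/|x|$ satisfies $\|[u,T_0]\|\geq1/n$.

Put $T:=T_0\theta(H)/\theta(\lambda)=\sqrt\eta\,G_+/\theta(\lambda)$. By the spectral theorem,
\[
\|T-T_0\|\leq\eta\sup|\theta'|/\theta(\lambda)\leq1/(8n).
\]
So $\|T\|\leq2$ and $\|[u,T]\|\geq3/(4n)$.

Let $f:=\alpha\lfloor u/\alpha\rfloor$, and let $P_k$ be multiplication by the indicator of $\{f=k\alpha\}$. As $|u-f-\alpha/2|\leq\alpha/2$, we have $\|[u-f,T]\|\leq\alpha\|T\|$. In the finite sum
\[
[f,T]=\sum_{k,l}\alpha(k-l)P_kTP_l,
\]
each of the two diagonals $k-l=\pm1$ has norm at most $\alpha\|T\|$. The terms with $|k-l|\geq2$ form an operator whose kernel is bounded by $3|T(x,y)|$ and vanishes unless $|u(x)-u(y)|>\alpha$. The latter inequality implies $\angle_p(x,y)>\alpha$. Estimating this operator by its Hilbert--Schmidt norm, we get
\[
\frac3{4n}\leq6\alpha+3\Big(\iint_{\{\angle_p(x,y)>\alpha\}}|T(x,y)|^2\,\dd\mu_g(x)\dd\mu_g(y)\Big)^{1/2}.
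\]
Since $6\alpha=1/(4n)$, the double integral is at least $1/(36n^2)$.
\end{proof}

\section{Flux and Hilbert--Schmidt Estimates}\label{estimates}

The points $x,y$ which contribute to Theorem \ref{transmission} may run off to infinity as $\eta\downarrow0$. Conservation of the current allows us to move the estimate back to a fixed neighbourhood of $p$.

\begin{lemma}\label{current}
Let $(g,V)$ be admissible and satisfy \eqref{lower}. Let $y\in M$, and let $\chi\geq0$ be a bounded Lipschitz function which vanishes on the closure of $B(y,\Lambda)$. Then
\[
2\eta\int_M\chi(x)|G_\pm(x,y)|^2\,\dd\mu_g(x)\leq\Lambda\int_M|\dd\chi(x)|_h\,|G_\pm(x,y)|^2\,\dd\mu_g(x).
\]
\end{lemma}

\begin{proof}
For $e$ in the fibre over $y$ put $\phi:=G_\pm(\cdot,y)e$. Then $\phi\in L^2$ and
\[
(H-\lambda\mp i\eta)\phi=\sqrt\eta\,\theta(H)(\cdot,y)e.
\]
The right hand side is smooth and supported in the closure of $B(y,\Lambda)$. Hence $\phi\in\Dom(H)$ and $\chi H\phi=(\lambda\pm i\eta)\chi\phi$. It follows that
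\[
2\eta\langle\phi,\chi\phi\rangle=\big|\langle\chi H\phi,\phi\rangle-\langle\phi,\chi H\phi\rangle\big|=\big|\langle\phi,[H,\chi]\phi\rangle\big|\leq\int_M|\dd\chi|_g|\phi|^2\,\dd\mu_g.
\]
Now sum over an orthonormal basis of vectors $e$.
\end{proof}

Choose $R_0\geq\Lambda+2$ with $\Lambda/\sinh(R_0-\Lambda)\leq\alpha/2$. Given $R\geq R_0$ and $p\in M$, define
\[
w_p(x,y):=\begin{cases}1/\sinh d(p,x)&\text{if }d(p,x)\geq R\text{ and }\angle_p(x,y)\geq\alpha/2,\\0&\text{otherwise,}\end{cases}
\]
and
\[
Y_p:=\sum_\pm\iint w_p(x,y)|G_\pm(x,y)|^2\,\dd\mu_g(x)\dd\mu_g(y),\qquad Z_p:=\|1_{B(p,R)}G_\pm\|_2^2.
\]
The quantity $Y_p$ accounts for the detours around $B(p,R)$.

\begin{theorem}[Flux inequality]\label{flux}
Let $(g,V)$ be admissible and satisfy \eqref{lower}. Let $p\in M$, and let $U\subset M$ be a Borel set with $\angle_p(x,y)\leq\alpha$ for all $x,y\in M\setminus U$. Then for all $R\geq R_0$, $\lambda\in\R$ and $0<\eta\leq\eta_\lambda$,
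\[
\sum_\pm\|1_{B(p,R)}G_\pm1_U\|_2^2+Y_p+\eta Z_p\geq b_\lambda:=\frac{\theta(\lambda)^2}{36^2n^3\Lambda}.
\]
\end{theorem}

\begin{proof}
Write $B:=B(p,R)$. If $\angle_p(x,y)>\alpha$, then $x\in U$ or $y\in U$. So Theorem \ref{transmission} and $|G_+(x,y)|=|G_-(y,x)|$ give
\begin{equation}\label{twosigns}
\frac{\theta(\lambda)^2}{36n^2}\leq\sum_\pm\eta\int_U\int_{\{x:\,\angle_p(x,y)>\alpha\}}|G_\pm(x,y)|^2\,\dd\mu_g(x)\dd\mu_g(y).
\end{equation}
The pairs with $x\in B$ or $y\in B$ contribute at most $4\eta Z_p$.

Fix $y\notin B$. Let $\kappa(s):=\min(1,\max(0,s-1))$ and
\[
\chi(x):=\kappa\big(2\angle_p(x,y)/\alpha\big)\,\kappa\big(d(p,x)\big).
\]
Then $\chi(x)=1$ if $x\notin B$ and $\angle_p(x,y)>\alpha$. If $d(x,y)\leq\Lambda$, then $\angle_p(x,y)\leq\alpha/2$ by \eqref{rauch} and the choice of $R_0$, so $\chi(x)=0$. Again by \eqref{rauch}, the gradient of $\angle_p(\cdot,y)$ has length at most $1/\sinh d(p,\cdot)$. Thus $\chi$ is Lipschitz, and almost everywhere
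\[
|\dd\chi(x)|_h\leq\frac3\alpha\big(1_B(x)+w_p(x,y)\big).
\]
Apply Lemma \ref{current} and integrate over $y\in U\setminus B$. As $3\Lambda/(2\alpha)=36n\Lambda$, the remaining pairs in \eqref{twosigns} contribute at most
\[
36n\Lambda\Big(\sum_\pm\|1_BG_\pm1_U\|_2^2+Y_p\Big).
\]
Dividing by $36n\Lambda\geq4$ completes the proof.
\end{proof}

The last estimate of this section will show that the density of states is locally finite. Let $D^E_g$ be the Dirac operator twisted by a Hermitian bundle $E$ of rank $r$ with a metric connection. The Lichnerowicz formula reads $(D_g^E)^2=\nabla^*\nabla+\mathscr R$, with $\mathscr R=\scal_g/4$ in the untwisted case. Let $\mathscr R^-$ be the negative part of the lowest eigenvalue of $\mathscr R$.

\begin{proposition}\label{dos}
Let $\Lambda^{-2}h\leq g\leq\Lambda^2h$, let $v$ be a smooth real function, and let $H=D_g^E+v$. For $\rho>0$ put $B:=B(o,\rho)$ and $B':=B(o,\rho+\Lambda+1)$. Then
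\[
\|1_B\theta(H)\|_2^2\leq C(1+q)^{n/2},\qquad q:=\sup_{B'}\big(v^2+\mathscr R^-\big),
\]
where $C$ depends only on $h,\rho,\Lambda,r$ and $\theta$.
\end{proposition}

\begin{proof}
By the min-max principle and Weyl's law for $h$, the $j$-th Dirichlet eigenvalue of the scalar Laplacian of $(B',g)$ is at least $cj^{2/n}$. Let $0<a_1\leq a_2\leq\dots$ be the Dirichlet eigenvalues of $\nabla^*\nabla$ on $B'$. By the Kato--Simon inequality \cite[Chapter VII]{Gu}, the fibrewise operator norm of the Dirichlet heat kernel of $\nabla^*\nabla$ is bounded by the scalar Dirichlet heat kernel. Hence $\sum_je^{-ta_j}\leq Ct^{-n/2}$ for all $t>0$. Taking $t=1/a_j$ gives $a_j\geq2c'j^{2/n}$ for some $c'>0$.

For $\phi\in W^{1,2}_0(B')$ one has $\|(H-i)\phi\|^2=\|H\phi\|^2+\|\phi\|^2$ and
\[
\|H\phi\|^2\geq\tfrac12\|D^E_g\phi\|^2-\|v\phi\|^2\geq\tfrac12\|\nabla\phi\|^2-q\|\phi\|^2.
\]
So $H-i$ maps $W^{1,2}_0(B')$ bijectively onto a closed subspace of $L^2$. Let $X$ be the inverse map, extended by zero on the orthogonal complement. By the min-max principle,
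\[
s_j(X)^{-2}\geq\max\big(1,c'j^{2/n}-q\big),
\]
and therefore $\|X\|_{2n}^{2n}\leq C(1+q)^{n/2}$.

By finite propagation speed, every section in the range of $\theta(H)1_B$ is smooth with compact support in $B'$. Thus $\theta(H)1_B=X^n(H-i)^n\theta(H)1_B$. H\"older's inequality for Schatten norms gives
\[
\|\theta(H)1_B\|_2\leq\|X\|_{2n}^n\,\sup_{t\in\R}|t-i|^n\theta(t),
\]
and the claim follows by taking adjoints.
\end{proof}

\section{Main Result}\label{mainres}

For a random admissible pair we define the mean displacement at time $t$ by
\[
\mathscr M(t):=\IE\int_\FD\int_Md(x,y)\big|[e^{-itH}\theta(H)](x,y)\big|^2\,\dd\mu_g(x)\dd\mu_g(y).
\]
We first prove a general version of the main result, which in odd dimensions also allows magnetic fields and twisting bundles.

\begin{theorem}\label{general}
Let $(g,V)$ be a random admissible pair on $M$. Assume that
\begin{itemize}
\item[(i)] \eqref{lower} holds almost surely, with a deterministic $\Lambda$;
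\item[(ii)] for all $\gamma\in\Gamma$, all Borel sets $A,B\subset M$ and all Schwartz functions $f$,
\[
\IE\|1_{\gamma A}f(H)1_{\gamma B}\|_2^2=\IE\|1_Af(H)1_B\|_2^2;
\]
\item[(iii)] $\IE\|1_\FD\theta(H)\|_2^2<\infty$.
\end{itemize}
Then the following statements hold.\\
a) Almost surely, $H$ has maximal absolutely continuous spectrum.\\
b) One has
\begin{equation}\label{ballistic}
\liminf_{T\to\infty}\frac1{T^2}\int_0^\infty e^{-t/T}\mathscr M(t)\,\dd t>0.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: mass transport.} By (iii), $\mathscr N(I):=\IE\|1_\FD\theta(H)1_I(H)\|_2^2$ defines a finite Borel measure on $\R$, and
\[
P(\lambda,\eta):=\IE\|1_\FD G_\pm\|_2^2=\int_\R\frac{\eta}{(t-\lambda)^2+\eta^2}\,\dd\mathscr N(t).
\]
By the Hardy--Littlewood maximal inequality, $P^*(\lambda):=\sup_{\eta>0}P(\lambda,\eta)$ is finite for almost every $\lambda$.

Let $\nu_\pm$ be the expectation of the random measure $|G_\pm(x,y)|^2\,\dd\mu_g(x)\dd\mu_g(y)$ on $M\times M$. Then $\nu_\pm(\FD\times M)=\nu_\pm(M\times\FD)=P(\lambda,\eta)$. By (ii), $\nu_\pm$ is $\sigma$-finite and invariant under the diagonal action of $\Gamma$. Decomposing either factor into translates of $\FD$, we get for every Borel function $w\geq0$
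\begin{equation}\label{mtp}
\int w\,\dd\nu_\pm=\int_{\FD\times M}\sum_{\gamma\in\Gamma}w(\gamma x,\gamma y)\,\dd\nu_\pm=\int_{M\times\FD}\sum_{\gamma\in\Gamma}w(\gamma x,\gamma y)\,\dd\nu_\pm.
\end{equation}
Let $p\in\Orb$. Since $w_p(\gamma x,\gamma y)=w_{\gamma^{-1}p}(x,y)$, Lemma \ref{thin} b) gives
\[
\sum_{\gamma\in\Gamma}w_p(\gamma x,\gamma y)\leq C_{\alpha/2}\,e^{-R}.
\]
Moreover, $B(p,R)$ is covered by a number $C(R)$ of translates of $\FD$ which is independent of $p$. Hence, for all $p\in\Orb$ and $\eta>0$,
\begin{equation}\label{expect}
\IE Y_p\leq2C_{\alpha/2}\,e^{-R}P^*(\lambda),\qquad\IE Z_p\leq C(R)P^*(\lambda).
\end{equation}

\emph{Step 2: a lower bound for the rank.} For integers $m\geq0$ and $l\geq1$ put
\[
\delta_{m,l}(\lambda,\eta):=\sum_{j>m}s_j\big(1_{B(o,l)}G_\pm(\lambda,\eta)\big)^2.
\]
Let $\mathscr E_m(\lambda)$ be the event that $\lim_{k\to\infty}\delta_{m,l}(\lambda,1/k)=0$ for every $l$. We claim that
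\begin{equation}\label{claim}
\IP(\mathscr E_m(\lambda))=0\qquad\text{whenever }P^*(\lambda)<\infty.
\end{equation}
Fix such a $\lambda$, write $b:=b_\lambda$, and let $\epsilon>0$. By \eqref{expect} and Markov's inequality we can choose first $R\geq R_0$ and then $L>0$ such that
\[
\IP\big(Y_p>b/4\ \text{ or }\ Z_p>L\big)\leq\epsilon\qquad\text{for all }p\in\Orb,\ \eta>0.
\]
Choose an integer $N\geq16(Lm+1)/b$ and take $p_i,U_i$, $i=1,\dots,N$, from Lemma \ref{cones}. Choose $l$ such that $K:=B(o,l)$ contains all the balls $B_i:=B(p_i,R)$. None of these choices depends on $\eta$.

Let $\eta\leq\min(\eta_\lambda,b/(4L))$. Call $i$ \emph{good} if $Y_{p_i}\leq b/4$ and $Z_{p_i}\leq L$. The expected number of indices which are not good is at most $\epsilon N$. So with probability at least $1-2\epsilon$ there are at least $N/2$ good indices. For each good $i$, Theorem \ref{flux} gives
\begin{equation}\label{good}
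\sum_\pm\|1_{B_i}G_\pm1_{U_i}\|_2^2\geq b/2.
\end{equation}
The singular value decomposition provides orthogonal projections $Q_\pm$ of rank at most $m$ with $\|1_KG_\pm(1-Q_\pm)\|_2^2=\delta_{m,l}(\lambda,\eta)$. For good $i$ we have $\|1_{B_i}G_\pm\|^2\leq Z_{p_i}\leq L$, and thus
\[
\|1_{B_i}G_\pm1_{U_i}\|_2^2\leq2L\|Q_\pm1_{U_i}\|_2^2+2\|1_KG_\pm(1-Q_\pm)1_{U_i}\|_2^2.
\]
Sum over both signs and all good $i$, and use that the $U_i$ are disjoint. If there are at least $N/2$ good indices, then \eqref{good} yields
\[
Nb/4\leq4Lm+4\delta_{m,l}(\lambda,\eta),
\]
which implies $\delta_{m,l}(\lambda,\eta)\geq1$. We have shown that $\IP(\delta_{m,l}(\lambda,\eta)<1)\leq2\epsilon$ for all small $\eta$. By Fatou's lemma, $\IP(\mathscr E_m(\lambda))\leq2\epsilon$. As $\epsilon$ was arbitrary, \eqref{claim} follows.

\emph{Step 3: proof of a).} By \eqref{claim} and Fubini's theorem, for almost every realization the set of $\lambda$ for which some $\mathscr E_m(\lambda)$ occurs has Lebesgue measure zero. Fix such a realization and apply Lemma \ref{multiplicity} to the Hilbert--Schmidt operators $1_{B(o,l)}\theta(H)$, $l\geq1$. It shows that $\mathscr E_m(\lambda)$ occurs for almost every $\lambda$ at which the absolutely continuous multiplicity of $H$ is at most $m$. So this multiplicity is infinite almost everywhere.

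\emph{Step 4: proof of b).} Take expectations in Theorem \ref{transmission} with $p=o$, and apply \eqref{mtp} to the indicator of $\{\angle_o(x,y)>\alpha\}$. By Lemma \ref{thin} b),
\[
\frac{\theta(\lambda)^2}{36n^2}\leq C_\alpha\,\eta\int_{M\times\FD}(1+d(x,y))\,\dd\nu_+\qquad\text{for }\eta\leq\eta_\lambda.
\]
From $(H-\lambda-i\eta)^{-1}=i\int_0^\infty e^{it\lambda-\eta t}e^{-itH}\,\dd t$ and Plancherel's theorem we obtain
\[
\int_\R|G_+(x,y)|^2\,\dd\lambda=2\pi\eta\int_0^\infty e^{-2\eta t}\big|[e^{-itH}\theta(H)](x,y)\big|^2\,\dd t.
\]
Integrating the previous inequality over $\lambda\in[0,1]$, we find a constant $c>0$ such that for all small $\eta$,
\[
c\leq\pi\eta\,\mathscr N(\R)+2\pi\eta^2\int_0^\infty e^{-2\eta t}\mathscr M(t)\,\dd t.
\]
With $T=1/(2\eta)$ this gives \eqref{ballistic}.
\end{proof}

\begin{theorem}\label{main}
Let $n\not\equiv0\pmod4$. Let $(g,V)$ be a stationary random pair consisting of a smooth metric and a smooth real function on $M$, with $g\sim h$ almost surely. Assume that \eqref{moment} holds for all compact $K\subset M$, or that $V^2+\scal_g^-$ is almost surely bounded on $M$. Put $H=D_g+V$.\\
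a) Almost surely, $H$ has maximal absolutely continuous spectrum. In particular, $\spec_{\mathrm{ac}}(H)=\R$ and $\spec_{\mathrm{ac}}(H^2)=[0,\infty)$, both with infinite multiplicity.\\
b) The ballistic lower bound \eqref{ballistic} holds.
\end{theorem}

\begin{proof}
For $k\in\IN$ consider the event that $k^{-2}h\leq g\leq k^2h$. Under the second alternative, intersect it with the event that $V^2+\scal_g^-\leq k$ on $M$. These events increase to a set of full probability. They are defined by $\Gamma$-invariant conditions, so conditioning on one of positive probability preserves stationarity. It suffices to prove both claims for the conditioned laws. We may therefore assume that \eqref{moment} holds and that $\Lambda^{-2}h\leq g\leq\Lambda^2h$ with a deterministic $\Lambda$.

We check the hypotheses of Theorem \ref{general}. Condition (i) is clear, and (iii) follows from Proposition \ref{dos} and \eqref{moment}. Every $\gamma\in\Gamma$ is an orientation preserving isometry from $(M,\gamma^*g)$ to $(M,g)$, and it lifts to the spinor bundles because $M$ is contractible. Hence
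\[
\|1_{\gamma A}f(D_g+V)1_{\gamma B}\|_2=\|1_Af(D_{\gamma^*g}+\gamma^*V)1_B\|_2,
\]
and (ii) follows from stationarity. The assertion on $H^2$ follows from the one on $H$ by the spectral theorem.
\end{proof}

\begin{corollary}\label{hodge}
Let $n$ be odd, and let $g$ be a stationary random metric which almost surely satisfies $g\sim h$ and has bounded curvature. Then, almost surely, the operator $\dd+\dd^*_g$ on differential forms has maximal absolutely continuous spectrum. In particular, the Hodge Laplacian, acting on the sum of all degrees, has absolutely continuous spectrum $[0,\infty)$ of infinite multiplicity.
\end{corollary}

\begin{proof}
After conditioning as above, all bounds are deterministic. Identify the complex exterior bundle with the complex Clifford bundle. Since $n$ is odd, the volume element is central and parallel, and it splits this bundle into two summands which are preserved by $\dd+\dd_g^*$. One of them is $\Sigma_g\otimes\Sigma_g^*$, and there $\dd+\dd_g^*$ equals $H:=D_g^E$ with $E=\Sigma_g^*$. Fix a unitary trivialization of $\Sigma_h^*$ and transport it to $\Sigma_g^*$. Then $H$ is the operator of an admissible pair which depends continuously on $g$. Condition (ii) of Theorem \ref{general} holds by naturality and stationarity, and (iii) holds by Proposition \ref{dos}. So the direct summand $H$ already has maximal absolutely continuous spectrum.
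\end{proof}

\begin{example}
Let $(M,h)=\mathbb H^n$ with $n\not\equiv0\pmod4$, and let $\Gamma$ be a torsion free, orientation preserving, cocompact lattice. Let $k\geq0$ be a smooth compactly supported symmetric $2$-tensor, let $v\in C_c^\infty(M,\R)$, and put
\[
g:=h+\sum_{\gamma\in\Gamma}\xi_\gamma\,\gamma^*k,\qquad V:=\sum_{\gamma\in\Gamma}\xi'_\gamma\,\gamma^*v.
\]
Here the pairs $(\xi_\gamma,\xi'_\gamma)$ are independent and identically distributed, $\xi_\gamma\geq0$ is bounded, and $\IE|\xi_\gamma'|^n<\infty$. Bernoulli variables of any size are allowed. Theorem \ref{main} applies to $(g,V)$ and also to $(h,0)$. The spectrum of $D_h$ is purely absolutely continuous (see \cite{Bu} and the discussion of $\mathbb H^n$ in \cite{BG}). Hence, almost surely, the absolutely continuous part of $D_g+V$ is unitarily equivalent to $D_h$.
\end{example}

\begin{example}\label{sharp}
Let $n=4k$ and let $(M,h)$ be the complex hyperbolic space of complex dimension $2k$. It is negatively curved and covers a closed oriented manifold \cite{Bor}. Camporesi and Pedon \cite{CP} proved that the continuous spectrum of $D_h$ is $(-\infty,-c]\cup[c,\infty)$, where $c>0$ depends on the normalization of $h$. So Theorem \ref{main} a) fails in every dimension divisible by four, already for $(g,V)=(h,0)$.
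\end{example}

\section{Application to Ricci Flow}\label{flow}

By a \emph{bounded Ricci flow} on $[0,S]$ we mean a smooth family $(g_s)_{s\in[0,S]}$ of complete metrics with $\partial_sg_s=-2\,\mathrm{Ric}_{g_s}$ whose curvature tensor is bounded on $M\times[0,S]$. By Shi's theorem \cite{Shi}, a complete metric whose curvature is bounded by $C$ is the initial value of such a flow, with $S>0$ depending only on $n$ and $C$. By Chen and Zhu \cite{CZ}, a bounded Ricci flow is determined by its initial value.

\begin{theorem}\label{ricci}
Let $n\not\equiv0\pmod4$, let $S>0$, and let $g$ be a stationary random metric on $M$. Assume that almost surely $g\sim h$ and there is a bounded Ricci flow $(g_s)_{s\in[0,S]}$ with $g_0=g$. Then for every $s\in[0,S]$ the following statements hold almost surely.\\
a) The absolutely continuous parts of $D_{g_s}$ and $D_g$ are unitarily equivalent, and $\spec_{\mathrm{ac}}(D_{g_s})=\R$.\\
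b) The absolutely continuous parts of $D^2_{g_s}$ and $D^2_g$ are unitarily equivalent, and $\spec_{\mathrm{ac}}(D^2_{g_s})=[0,\infty)$. For odd $n$ the same holds for the Hodge Laplacians on the sum of all degrees.
\end{theorem}

\begin{proof}
Along a solution of the Ricci flow equation with bounded curvature one has $e^{-Cs}g_0\leq g_s\leq e^{Cs}g_0$ for some $C$. So if $g_0\sim h$, then $g_s\sim h$, and completeness is automatic. The bounded Ricci flows with $g_0\sim h$ thus form a Borel subset of the Polish space of smooth families of metrics on $[0,S]$. Evaluation at $s=0$ is continuous, and it is injective on this subset by \cite{CZ}. By the Lusin--Souslin theorem its image is Borel and its inverse is a Borel map. By uniqueness, the inverse commutes with pullback by $\Gamma$.

It follows that $g_s$ is a stationary random metric. Almost surely it satisfies $g_s\sim h$ and has bounded curvature. By Theorem \ref{main}, both $D_g$ and $D_{g_s}$ have maximal absolutely continuous spectrum almost surely. This proves a) and the first part of b). The last assertion follows in the same way from Corollary \ref{hodge}.
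\end{proof}

\begin{remark}\label{nodecay}
Integral criteria such as those of \cite{GT,BG} do not apply to nontrivial stationary perturbations. Indeed, let $f\geq0$ be a stationary random function, for example $|g-h|_h$ or $|\mathrm{Ric}_g|_g$, and put $I:=\int_Mf\,\dd\mu_h$. The infinitely many numbers
\[
\IE\Big[1_{\{0<I<\infty\}}\,I^{-1}\int_{\gamma\FD}f\,\dd\mu_h\Big],\qquad\gamma\in\Gamma,
\]
are all equal, and their sum is $\IP(0<I<\infty)$. Hence $I\in\{0,\infty\}$ almost surely.
\end{remark}

\appendix

\section{The Mod $2$ Index}

The following is a form of the homotopy invariance of the mod $2$ index of Atiyah and Singer \cite{AS}; see also \cite{SB}. We include a proof which is adapted to operators with a fixed domain. Scalar products are antilinear in the first argument.

\begin{lemma}\label{modtwo}
Let $\mathscr D$ be a Hilbert space which is continuously and densely embedded in a complex Hilbert space $\mathscr H$, and let $J$ be antiunitary on $\mathscr H$. Let $A^s:\mathscr D\to\mathscr H$, $s\in[0,1]$, be a norm continuous family of Fredholm operators of index zero. Assume that the bilinear forms $b_s(\phi,\psi):=\langle J\phi,A^s\psi\rangle$ on $\mathscr D$ are skew-symmetric. Then the parity of $\dim\ker A^s$ does not depend on $s$.
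\end{lemma}

\begin{proof}
Fix $s_0$, and put $K:=\ker A^{s_0}$ and $\mathscr D':=\mathscr D\cap K^\perp$, with orthogonal complements taken in $\mathscr H$. By skew-symmetry $JK\perp\Ran A^{s_0}$. As the index is zero, $\Ran A^{s_0}=(JK)^\perp$. Let $\Pi$ be the orthogonal projection onto this space. For $s$ close to $s_0$, the map $\Pi A^s:\mathscr D'\to(JK)^\perp$ is bijective. So $K_s:=\ker\Pi A^s$ is a complement of $\mathscr D'$ in $\mathscr D$, and $\dim K_s=\dim K$.

Clearly $\ker A^s\subset K_s$. Since $A^sK_s\subset JK$, we have $b_s(\mathscr D',K_s)=0$. As $J\mathscr D$ is dense, it follows that $\ker A^s$ is the radical of the restriction of $b_s$ to $K_s$. A skew-symmetric form has even rank, so $\dim\ker A^s\equiv\dim K\pmod2$. Thus the parity is locally constant.
\end{proof}

\section{Spectral Multiplicity}

Let $H$ be self-adjoint in a separable complex Hilbert space $\mathscr H$, and let $\pi_{\mathrm{ac}}$ be the projection onto its absolutely continuous subspace. This subspace is a direct integral $\int_\R^\oplus\mathfrak h_t\,\dd t$ on which $H$ acts as multiplication by $t$. The \emph{absolutely continuous multiplicity} of $H$ is the almost everywhere defined function $t\mapsto\dim\mathfrak h_t\in\{0,1,\dots,\infty\}$. It determines the absolutely continuous part of $H$ up to unitary equivalence. The next lemma is a standard consequence of trace class scattering theory, cf.\ \cite{Ya}.

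\begin{lemma}\label{multiplicity}
Let $Z$ be a Hilbert--Schmidt operator in $\mathscr H$ and let $m\geq0$ be an integer. Then for almost every $\lambda$ with $\dim\mathfrak h_\lambda\leq m$,
\[
\lim_{\eta\downarrow0}\sum_{j>m}s_j\big(\sqrt\eta\,Z(H-\lambda\mp i\eta)^{-1}\big)^2=0.
\]
\end{lemma}

\begin{proof}
Put $p_\eta(t):=\eta/((t-\lambda)^2+\eta^2)$. The squares of the singular values in question are the singular values of $\Pi_\eta:=Zp_\eta(H)Z^*$.

The operator $Zp_\eta(H)(1-\pi_{\mathrm{ac}})Z^*$ is nonnegative, and its trace is the Poisson integral of a finite singular measure. So it tends to zero in trace norm for almost every $\lambda$.

The Hilbert--Schmidt operator $\pi_{\mathrm{ac}}Z^*$ is given by a measurable family of operators $X_t:\mathscr H\to\mathfrak h_t$ with $\int\|X_t\|_2^2\,\dd t<\infty$. Hence
\[
Zp_\eta(H)\pi_{\mathrm{ac}}Z^*=\int_\R p_\eta(t)X_t^*X_t\,\dd t
\]
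as a Bochner integral in the trace class. It converges in trace norm to $\pi X_\lambda^*X_\lambda$ at every Lebesgue point $\lambda$ of $t\mapsto X_t^*X_t$.

If $\dim\mathfrak h_\lambda\leq m$, then $X_\lambda^*X_\lambda$ has rank at most $m$. So for almost every such $\lambda$,
\[
\sum_{j>m}s_j(\Pi_\eta)\leq\|\Pi_\eta-\pi X_\lambda^*X_\lambda\|_1\longrightarrow0.\qedhere
\]
\end{proof}

\end{document}
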